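\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\cF{\mathcal{F}}
\def\cH{\mathcal{H}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\vol{\operatorname{vol}}

\begin{document}
\title{The Cohomological Equation for Accessible Partially Hyperbolic Diffeomorphisms without Bunching}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $f$ be a $C^\infty$ accessible partially hyperbolic diffeomorphism, with center of any dimension and with no bunching assumption, and let $\varphi$ be a $C^\infty$ function. We prove that a continuous solution of $\varphi=u\circ f-u+c$ is $C^\infty$ everywhere as soon as it is approximately smooth at one point. As a consequence, if $f$ preserves volume with nonzero Lyapunov exponents, or has a Gibbs $u$-state with negative center exponents, then the equation has a $C^\infty$ solution exactly when $\varphi$ has trivial periodic cycle functional. This covers a $C^1$-open and dense set of volume-preserving partially hyperbolic diffeomorphisms of any closed connected manifold.
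\end{abstract}

\section{Introduction}
Given a diffeomorphism $f$ of a closed connected Riemannian manifold $M$ and a function $\varphi:M\to\R$, the \emph{cohomological equation} asks for a function $u$ and a constant $c$ with
\begin{equation}\label{eq:coh}
\varphi=u\circ f-u+c.
\end{equation}
One wants to know when a solution exists, and whether smooth data give a smooth solution. This paper is about the second question for partially hyperbolic systems. We write $d=\dim M$, and $m$ for the normalized volume.

The diffeomorphism $f$ is \emph{partially hyperbolic} if there is a continuous invariant splitting $TM=E^s\oplus E^c\oplus E^u$, with $E^s$ and $E^u$ nontrivial, and a metric in which
$$\|Df\,v^s\|<1<\|Df\,v^u\|,\qquad \|Df\,v^s\|<\|Df\,v^c\|<\|Df\,v^u\|$$
for all unit vectors $v^\sigma\in E^\sigma(x)$ and all $x$. When $E^c=0$, it is \emph{Anosov}. The bundles $E^s,E^u$ are tangent to invariant foliations $\cF^s,\cF^u$. An \emph{$su$-path} is a concatenation of finitely many arcs, called \emph{legs}, each inside a leaf of $\cF^s$ or $\cF^u$. If any two points are joined by an $su$-path, $f$ is \emph{accessible}.

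Bunching conditions keep the center close to conformal or isometric. Put
$$\nu_*=\max\{\|Df|_{E^s}\|,\|(Df|_{E^u})^{-1}\|\},\quad \gamma=\|(Df|_{E^c})^{-1}\|^{-1},\quad \hat\gamma=\|Df|_{E^c}\|^{-1}.$$
\emph{Center bunching} means $\nu_*<\gamma\hat\gamma$. \emph{Strong $r$-bunching} is a list of inequalities that includes $\nu_*<\min\{\gamma^r,\hat\gamma^r\}$; see \cite{W}.

For Anosov systems both questions have classical answers. Say that $\varphi$ has \emph{constant periodic data} if it has the same average on all periodic orbits.

\begin{theorem}\label{thm:anosov}
{\rm(\cite{Li,LMM,J})} Let $f$ be a transitive $C^\infty$ Anosov diffeomorphism and $\varphi\in C^\infty(M)$.
\begin{enumerate}[{\bf I.}]
\item {\bf Existence.} Constant periodic data is necessary and sufficient for \eqref{eq:coh} to have a continuous solution.
\item {\bf Smoothness.} All continuous solutions are $C^\infty$.
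\end{enumerate}
\end{theorem}

In the partially hyperbolic setting, Katok and Kononenko \cite{KK} replaced periodic orbits by closed $su$-paths. For H\"older $\varphi$, a stable or unstable leg from $x$ to $y$ is given the value
\begin{equation}\label{eq:pcf}
-\sum_{n\ge0}\big(\varphi(f^ny)-\varphi(f^nx)\big)\qquad\text{or}\qquad\sum_{n\ge1}\big(\varphi(f^{-n}y)-\varphi(f^{-n}x)\big),
\end{equation}
respectively. Adding these values along a path defines the \emph{periodic cycle functional} of $\varphi$. It is \emph{trivial} if it vanishes on all closed $su$-paths. The main general result is due to Wilkinson.

\begin{theorem}\label{thm:W}
{\rm(\cite[Theorem A]{W})} Let $f$ be an accessible partially hyperbolic diffeomorphism and let $\varphi$ be H\"older continuous.
\begin{enumerate}[{\bf I.}]
\item {\bf Existence.} Triviality of the periodic cycle functional is necessary and sufficient for \eqref{eq:coh} to have a continuous solution.
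\item {\bf H\"older regularity.} All continuous solutions are H\"older.
\item {\bf Measurable rigidity.} If $f$ is $C^2$, volume-preserving and center bunched, each measurable solution agrees almost everywhere with a continuous one.
\item {\bf Higher regularity.} Let $f,\varphi$ be $C^k$ with $k\ge2$, and let $r=1$ or $r<k-1$. If $f$ is strongly $r$-bunched, all continuous solutions are $C^r$.
\end{enumerate}
\end{theorem}

Part IV gives $C^\infty$ solutions only if $f$ is strongly $r$-bunched for every $r$. This forces all center exponents of all invariant measures to vanish. Without bunching, the theorem does not give even one derivative. Other smoothness results assume that $E^s$ and $E^u$ are smooth \cite{KK}, or concern toral automorphisms \cite{V} and compact group extensions \cite{Do}. For non-accessible systems on $3$-manifolds, Li and Shi \cite{LS} solve \eqref{eq:coh} in the jointly integrable case. Their higher regularity statements require bunching or a Diophantine condition on a rigid center.

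Our first result holds for every accessible system.

\begin{definition}
A function $u$ is \emph{approximately smooth at $x_0$} if there is a Borel set $G$ with positive lower Lebesgue density at $x_0$ such that, in a chart centered at $x_0$, for every $N$ there is a polynomial $P_N$ with $|u(y)-P_N(y)|=O(|y|^N)$ for $y\in G$.
\end{definition}

\begin{theorem}\label{thm:A}
Let $f$ be a $C^\infty$ accessible partially hyperbolic diffeomorphism and $\varphi\in C^\infty(M)$. A continuous solution of \eqref{eq:coh} that is approximately smooth at one point is $C^\infty$ on $M$.
\end{theorem}

Pesin theory supplies such a point for large classes of systems. A \emph{Gibbs $u$-state} is an invariant probability with absolutely continuous conditional measures along $\cF^u$.

\begin{theorem}\label{thm:B}
Let $f$ be a $C^\infty$ accessible partially hyperbolic diffeomorphism satisfying one of the following conditions.
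\begin{enumerate}[(a)]
\item There is an invariant probability $\mu\ll m$ with no zero Lyapunov exponent. More generally, the Oseledets space of exponent zero may be spanned, $\mu$-almost everywhere, by finitely many $f$-invariant $C^\infty$ vector fields on $M$.
\item Either $f$ or $f^{-1}$ has a Gibbs $u$-state whose center exponents are all negative.
\end{enumerate}
Then the following hold for $\varphi\in C^\infty(M)$.
\begin{enumerate}[{\bf I.}]
\item {\bf Existence.} Triviality of the periodic cycle functional is necessary and sufficient for \eqref{eq:coh} to have a $C^\infty$ solution.
\item {\bf Smoothness.} All continuous solutions are $C^\infty$.
\item {\bf Stability.} The space $\{u\circ f-u+c: u\in C^\infty(M),\ c\in\R\}$ is closed in $C^\infty(M)$. For every $j$ there are $k$ and $C$ such that solutions of mean zero satisfy $\|u\|_{C^j}\le C\|\varphi\|_{C^k}$.
\end{enumerate}
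\end{theorem}

Neither theorem assumes bunching, dynamical coherence, local accessibility, or a bound on $\dim E^c$. Condition (b) includes the dissipative systems with mostly contracting center of \cite{BV}. The second form of (a) allows time-one maps of flows and compact group extensions.

\begin{corollary}\label{cor:generic}
The conclusions of Theorem \ref{thm:B} hold on a $C^1$-open and dense subset of the $C^\infty$ volume-preserving partially hyperbolic diffeomorphisms of $M$.
\end{corollary}

Under center bunching we recover Theorem \ref{thm:anosov} in its original form, with periodic orbits as the only obstruction.

\begin{corollary}\label{cor:periodic}
Let $f$ be a $C^\infty$ volume-preserving, accessible, center bunched partially hyperbolic diffeomorphism whose Lyapunov exponents with respect to $m$ are nonzero. For $\varphi\in C^\infty(M)$, equation \eqref{eq:coh} has a $C^\infty$ solution if and only if $\varphi$ has constant periodic data.
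\end{corollary}

\begin{remark}
Accessibility cannot be dropped. The product of a hyperbolic toral automorphism and a Liouville rotation satisfies (a), and a lacunary Fourier series on the circle gives a continuous non-smooth solution with smooth data. On the other hand, we do not know whether (a) and (b) can be dropped. Theorem \ref{thm:A} reduces this question to approximate smoothness at one point, but we do not prove the latter for general systems with zero exponents.
\end{remark}

As in \cite{NT,W}, we study the graph of $u$ in $M\times\R$. Without bunching, holonomies need not be Lipschitz, and they cannot be used to move derivatives. We move a number instead: the codimension of a space of test functions that are $\delta^N$-small on a piece of the graph. On a smooth piece this number is $O(N^d)$. We show that following a leg costs only a bounded factor in $N$. Polynomials of degree $D$ in $d+1$ variables form a space of dimension of order $D^{d+1}$, so the graph satisfies algebraic equations with precision much better than $\delta^D$. This yields one ball on which $u$ is very close to a polynomial. A second dynamical argument carries the approximation from that ball to every point.

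The dimension count is Siegel's lemma, in the spirit of Bombieri and Pila \cite{BoP}. Related ideas appear in the study of pluripolar graphs and Kolmogorov dimension \cite{CLP,Er}. The interpolation in Section \ref{sec:nuh} follows Journ\'e \cite{J}, and Whitney regularity on Pesin sets goes back to de la Llave \cite{dlL}. The new ingredient is the passage from one point to the whole manifold.

\medskip
\noindent{\bf Organization of this paper:} Section \ref{sec:prelim} collects preliminaries. Section \ref{sec:ball} produces the ball. Theorem \ref{thm:A} is proved in Section \ref{sec:acc}, and Theorem \ref{thm:B} and the corollaries in Section \ref{sec:nuh}.

\section{Preliminaries}\label{sec:prelim}
From now on $f$ is $C^\infty$, partially hyperbolic and accessible, $\varphi$ is $C^\infty$, and $u$ is a continuous solution. Subtracting $c$ from $\varphi$, we assume $c=0$. Put $S_n\varphi=\sum_{i<n}\varphi\circ f^i$, so that $u\circ f^n=u+S_n\varphi$.

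Constants $C$ may change from line to line. They may depend on $f,\varphi,u$ and on parameters already fixed, such as degrees and orders of derivatives. They never depend on the points or on the small scales $\delta$ and $r$. We write $\cF^\sigma_\rho(y)$ for the ball of radius $\rho$ in a leaf, and $\vol$ for volume inside a leaf.

\begin{lemma}\label{lem:fol}
{\rm(\cite{BrP,HPS,PSW})} The leaves of $\cF^s$ and $\cF^u$ are uniformly $C^\infty$. There are $\ell\in(0,1)$, $\theta\in(0,1)$ and finitely many foliation boxes, with plaques of diameter at most $1$, such that every leg of length at most $\ell$ lies, with its $\ell$-neighborhood, in a box for its foliation. In that box:
\begin{enumerate}
\item a plaque passing within $r$ of one end of the leg passes within $Cr^\theta$ of the other end;
\item for a finite measure $dL$ on the set of plaques and every Borel set $E$,
$$C^{-1}m(E)\le\int\vol(E\cap L)\,dL\le Cm(E).$$
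\end{enumerate}
\end{lemma}

The next two lemmas are standard; compare \cite{W}.

\begin{lemma}\label{lem:K}
There is $K$ such that any two points are joined by an $su$-path with $K$ legs of length at most $\ell$, alternately stable and unstable. Legs may be trivial.
\end{lemma}
\begin{proof}
Fix $x$. The set reached from $x$ by $k$ such legs is compact. By Baire's theorem one of these sets contains a nonempty open set $O$. The sets reached from $O$ by $k$ legs of length less than $\ell$ are open, increase with $k$, and cover $M$. So one of them is $M$. Join two given points through $x$.
\end{proof}

\begin{lemma}\label{lem:leaf}
The solution $u$ is uniformly $C^\infty$ along the leaves of $\cF^s$ and $\cF^u$. The $C^1$ functions with trivial periodic cycle functional form a closed subspace $\mathcal B$ of $C^1(M)$. Each $\psi\in\mathcal B$ has a unique continuous solution $\mathcal S\psi$ of mean zero, and $\mathcal S:\mathcal B\to C^0(M)$ is a bounded linear operator.
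\end{lemma}
\begin{proof}
For a leg from $x$ to $y$, the series \eqref{eq:pcf} telescopes to $u(y)-u(x)$. All derivatives of $f^n$ along stable leaves, and of $f^{-n}$ along unstable leaves, decay exponentially. So the series converges in every $C^j$ along leaves. The value of a leg is a bounded functional on $C^1(M)$, uniformly over legs of length at most $\ell$. The remaining assertions follow from Theorem \ref{thm:W} and Lemma \ref{lem:K}.
\end{proof}

By Theorem \ref{thm:W}, after decreasing $\theta$ we may assume that $u$ is $\theta$-H\"older. Put
$$F(x,\tau)=(fx,\tau+\varphi(x)),\qquad \hat u(x)=(x,u(x)),$$
so that $F\circ\hat u=\hat u\circ f$. Let $C_b^\infty$ be the space of functions on $M\times\R$ with all derivatives bounded, and let $\|\cdot\|_k$ be the $C^k$ norm. Fix $\Lambda>\max\{2,\|DF^{\pm1}\|\}$. The chain rule gives
\begin{equation}\label{eq:growth}
\|h\circ F^{\pm n}\|_k\le C_k\Lambda^{kn}\|h\|_k\qquad(n\ge0).
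\end{equation}

We also need two facts about polynomials. Here $\|Q\|$ is the largest modulus of a coefficient of $Q$, and $B_\C$ denotes a complex ball.

\begin{lemma}\label{lem:poly}
Let $Q\ne0$ be a polynomial of degree at most $D$ on $\C^p$. Let $X\subset\R^p$ be a ball and $0<\kappa\le1$. The constants below depend only on $p,D,X$.
\begin{enumerate}
\item If $x\in X$ and $Q$ has no zero in $B_\C(x,2\kappa)$, then $2^{-D}\le|Q/Q(x)|\le2^D$ on $B_\C(x,\kappa)$, and $|Q(x)|\ge C^{-1}\kappa^D\|Q\|$.
\item The set of $x\in X$ for which $Q$ has a zero in $B_\C(x,\kappa)$ has measure at most $C\kappa$.
\end{enumerate}
\end{lemma}
\begin{proof}
On a complex line through $x$ we have $Q=Q(x)\prod(1-w/w_i)$ with $|w_i|\ge2\kappa$. This gives the first bound in (1), and Cauchy's estimates give the second.

For (2), fix finitely many real unit vectors $e$ such that no nonzero homogeneous polynomial of degree at most $D$ vanishes on all of them. Let $B$ be a large constant. By Fubini's theorem, for $x$ outside a set of measure $CB\kappa$, none of the polynomials $w\mapsto Q(x+we)$ has a complex root with $|w|\le B\kappa$. For such $x$, the homogeneous Taylor components $Q_j$ of $Q$ at $x$ satisfy $|Q_j(e)|\le C(B\kappa)^{-j}|Q(x)|$ for each $e$. Hence $\|Q_j\|\le C(B\kappa)^{-j}|Q(x)|$. If $B$ is large, the constant term dominates on $B_\C(x,\kappa)$.
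\end{proof}

\section{Polynomial approximation on a ball}\label{sec:ball}
In this section $u$ is approximately smooth at $x_0$, with associated set $G$. Fix an integer $\lambda\ge4/\theta$.

\begin{definition}
A set $A\subset M$ is \emph{$(\delta,N,R)$-thin} if there is a linear subspace $\cH\subset C_b^\infty$ of codimension at most $R$ such that
$$|h(\hat u(y))|\le\delta^N\|h\|_{\lambda N}\qquad\text{for all } y\in A,\ h\in\cH.$$
\end{definition}

\begin{lemma}\label{lem:seed}
For every integer $N\ge1$ and all small $\delta$, the set $G\cap B(x_0,\delta)$ is $(\delta,N,(2N)^d)$-thin.
\end{lemma}
\begin{proof}
Let $\cH$ consist of those $h$ for which $y\mapsto h(y,P_{2N}(y))$ has vanishing derivatives of all orders less than $2N$ at $x_0$. These are at most $(2N)^d$ linear conditions. They give $|h\circ\hat u|\le C\delta^{2N}\|h\|_{2N}$ on $G\cap B(x_0,\delta)$.
\end{proof}

The next lemma is the key step. The codimension $R$ does not change, and the loss $b$ does not depend on $N$.

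\begin{lemma}\label{lem:leg}
For every $T\ge1$ there is an integer $b=b(T)\ge1$ with the following property, for every integer $N\ge1$ and all $\delta<\delta_0(T,N)$. Let $A$ be a $(\delta,bN,R)$-thin Borel set, $x\in M$ and $\sigma\in\{s,u\}$. Then the Borel set
$$A'=\big\{y\in B(x,\delta):\ \vol\big(A\cap\cF^\sigma_1(y)\big)\ge\delta^T\big\}$$
is $(\delta,N,R)$-thin.
\end{lemma}
\begin{proof}
We treat $\sigma=s$; for $\sigma=u$ replace $F$ by $F^{-1}$. Put $\varepsilon=1/(4\lambda)$ and $k=\lambda N$, so that $\varepsilon k=N/4$. Let $n$ be the largest integer with $\Lambda^n\le\delta^{-\varepsilon}$. There is $\beta>0$, independent of $N$, $T$ and $\delta$, such that
$$f^n\big(\cF^s_1(y)\big)\subset\cF^s_{C\delta^\beta}(f^ny)\qquad\text{for all }y.$$

Given $h\in C_b^\infty$, take the Taylor polynomial of degree $k-1$ of $h\circ F^{-n}$ at $\hat u(f^nx)$, in a chart of uniform size. Multiply it by a fixed cutoff equal to $1$ near that point, and call the result $p_h$. The map $h\mapsto p_h$ is linear. Let $\cH$ be the subspace associated with $A$, and put
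$$\cH'=\{h:\ p_h\circ F^n\in\cH\}.$$
Its codimension is at most $R$. Let $h\in\cH'$ with $\|h\|_k\le1$, and put $q=p_h\circ\hat u$.

By \eqref{eq:growth}, $\|p_h\|_j\le C_j\delta^{-N/4}$ for \emph{every} $j$. If $y\in B(x,\delta)$, the points $\hat u(f^ny)$ and $\hat u(f^nx)$ are $C\delta^{\theta-\varepsilon}$-close. Taylor's formula gives
\begin{equation}\label{eq:far}
|h(\hat u(y))-q(f^ny)|\le C\delta^{(\theta-2\varepsilon)k}\le C\delta^{2N}.
\end{equation}
On the other hand, thinness of $A$ and \eqref{eq:growth} give
\begin{equation}\label{eq:near}
|q|\le\delta^{bN}\|p_h\circ F^n\|_{\lambda bN}\le C\delta^{bN-bN/4-N/4}\le C\delta^{bN/2}\qquad\text{on }f^n(A).
\end{equation}

Now let $y\in A'$. The set $f^n(A\cap\cF_1^s(y))$ has leaf volume at least $\delta^{T+d}$, and lies within $C\delta^\beta$ of $f^ny$ in the leaf. Use a uniformly smooth chart of the leaf centered at $f^ny$. By polar coordinates, some line through the origin meets this set in length at least $C^{-1}\delta^{T+d}$. Hence, for any fixed $j$, the intersection contains $j$ points at mutual distances at least $C^{-1}\delta^{T+d}$.

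By Lemma \ref{lem:leaf}, the $j$-th derivative of $q$ along this line is at most $C\delta^{-N/4}$. Apply Lagrange interpolation at the $j$ points, with its remainder formula. By \eqref{eq:near},
$$|q(f^ny)|\le C\delta^{-(T+d)j}\delta^{bN/2}+C\delta^{-N/4}\delta^{\beta j}.$$
Take $j=\lceil3/\beta\rceil N$ and $b\ge2(T+d)\lceil3/\beta\rceil+4$. Both terms are then at most $C\delta^{2N}$. With \eqref{eq:far}, this gives $|h(\hat u(y))|\le\delta^N$ for small $\delta$.
\end{proof}

Accessibility and absolute continuity now spread thin sets over $M$.

\begin{proposition}\label{prop:cover}
Put $n_0=dK+1$. For every $N_0\ge1$ there is $C_0$ with the following property. For every integer $N\ge1$ and all small $\delta$, there are at most $\delta^{-n_0}$ sets, each $(\delta,N,C_0N^d)$-thin, whose union is $\delta^{N_0}$-dense in $M$.
\end{proposition}
\begin{proof}
Define exponents, all independent of $N$, by
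$$a_K=N_0+1,\quad a_i=2a_{i+1}/\theta,\qquad T_0=da_0+1,\quad T_{i+1}=T_i+da_{i+1}+1.$$
Let $\sigma_1,\dots,\sigma_K$ be the alternating types of the legs in Lemma \ref{lem:K}. Fix a $\delta/2$-dense set of at most $C\delta^{-d}$ points. For each sequence $x_1,\dots,x_K$ of these points, put $A_0=G\cap B(x_0,\delta)$ and
$$A_{i+1}=\big\{y\in B(x_{i+1},\delta):\ \vol\big(A_i\cap\cF_1^{\sigma_{i+1}}(y)\big)\ge\delta^{T_i+1}\big\}.$$
There are at most $\delta^{-n_0}$ sequences. Let $B=\prod_{i<K}b(T_i+1)$. Apply Lemma \ref{lem:seed} with $BN$, and then Lemma \ref{lem:leg} $K$ times. This shows that each $A_K$ is $(\delta,N,(2BN)^d)$-thin, so we take $C_0=(2B)^d$.

Given $y\in M$, choose a path as in Lemma \ref{lem:K} with corners $y_0=x_0,y_1,\dots,y_K=y$. Choose $x_i$ within $\delta/2$ of $y_i$ for $i\ge1$. It suffices to prove the following claim, since the case $i=K$ shows that $A_K$ meets $B(y,\delta^{N_0})$.

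\begin{claim}
The set $E_i=A_i\cap B(y_i,\delta^{a_i})$ satisfies $m(E_i)\ge\delta^{T_i}$ for $0\le i\le K$.
\end{claim}

For $i=0$ this follows from the positive lower density of $G$. Assume it for $i$, and work in the foliation box of the leg from $y_i$ to $y_{i+1}$. Call a plaque $L$ \emph{good} if $\vol(E_i\cap L)\ge\delta^{T_i+1}$. The other plaques carry a part of $E_i$ of measure at most $C\delta^{T_i+1}$. So the good plaques have $dL$-measure at least $C^{-1}\delta^{T_i}$.

Each good plaque passes within $C\delta^{2a_{i+1}}$ of $y_{i+1}$. It therefore meets $B(y_{i+1},\delta^{a_{i+1}})$ in volume at least $C^{-1}\delta^{da_{i+1}}$. All points of this intersection belong to $A_{i+1}$. Hence $m(E_{i+1})\ge C^{-1}\delta^{T_i+da_{i+1}}\ge\delta^{T_{i+1}}$.
\end{proof}

\begin{definition}
Let $\mathbf C=(C_j)_{j\ge1}$. We call $u$ \emph{$(N,\mathbf C)$-regular} on $B(y,r)$ if there is a $C^\infty$ function $v$ on this ball with
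$$|u-v|\le r^N,\qquad \|D^jv\|\le C_jr^{-j}\quad\text{for all }j\ge1.$$
\end{definition}

\begin{proposition}\label{prop:ball}
For every integer $N\ge1$ there is $\mathbf C$ such that, for all small $r$, the function $u$ is $(N,\mathbf C)$-regular on some ball of radius $r$.
\end{proposition}
\begin{proof}
Put $r=\delta^{4n_0+4}$ and $N_1=(4n_0+4)N+n_0+1$. Choose an integer $N_0$ with $\theta N_0\ge N_1+n_0+2$, and let $C_0$ be given by Proposition \ref{prop:cover}. Then choose $D$ so large that
$$\binom{D+d+1}{d+1}>C_0(N_0D)^d.$$
Take the family of $(\delta,N_0D,C_0(N_0D)^d)$-thin sets $A$ given by that proposition.

Fix a chart with range $(-3,3)^d$. Multiplication by a cutoff embeds the real polynomials in $(x,\tau)\in\R^{d+1}$ of degree at most $D$ into $C_b^\infty$. By the choice of $D$, for each $A$ there is such a polynomial $Q_A$ with $\|Q_A\|=1$ and
\begin{equation}\label{eq:Q}
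|Q_A(y,u(y))|\le C\delta^{N_0D}\qquad\text{for }y\in A\cap[-2,2]^d.
\end{equation}

Write $Q_A=\sum_i q_{A,i}(x)\tau^i$, and let $\tilde Q_A$ be the product of the distinct irreducible factors of $Q_A$. Consider all the nonzero $q_{A,i}$. When $Q_A$ involves $\tau$, consider also the resultant in $\tau$ of $\tilde Q_A$ and $\partial_\tau\tilde Q_A$. These are at most $C\delta^{-n_0}$ nonzero polynomials in $x$, of bounded degree.

Put $\kappa=\delta^{n_0+1}$. By Lemma \ref{lem:poly}(2), there is $x_*\in[-1,1]^d$ such that none of these polynomials vanishes on $B_\C(x_*,4\kappa)$. Over $\Omega=B_\C(x_*,2\kappa)$, the complex zero set of each $Q_A$ is then a union of at most $D$ graphs of holomorphic functions $\zeta$. We retain only those $\zeta$ with $|\zeta|\le\|u\|_{C^0}+1$ at some point of $\Omega$.

\begin{claim}
Each retained function is bounded by $C$ on $\Omega$.
\end{claim}

Suppose $\zeta(x)\ne0$. The two largest terms of the vanishing sum $\sum_iq_{A,i}(x)\zeta(x)^i$ have moduli within a factor $D$ of each other. By Lemma \ref{lem:poly}(1), $\log|\zeta(x)|$ is therefore within $C$ of one of the numbers
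$$\frac1{i'-i}\log\left|\frac{q_{A,i}(x_*)}{q_{A,i'}(x_*)}\right|,\qquad i<i',\quad q_{A,i}\,q_{A,i'}\ne0.$$
There are boundedly many such numbers, and $\Omega$ is connected. So either $\zeta\equiv0$, or the oscillation of $\log|\zeta|$ is at most $C$. This proves the claim.

By Cauchy's estimates, each retained $\zeta$ is $C\kappa^{-1}$-Lipschitz on $B(x_*,\kappa)$. On $B(x_*,\kappa^2)$ it is within $C\kappa^{N_1+1}$ of its Taylor polynomial of degree $N_1$.

Let $y\in A\cap B(x_*,\kappa)$. By Lemma \ref{lem:poly}(1), $\|Q_A(y,\cdot)\|\ge C^{-1}\kappa^D$. If $Q_A(y,\cdot)$ has no root within $\rho\le1$ of $u(y)$, the same lemma in one variable gives $|Q_A(y,u(y))|\ge C^{-1}(\rho\kappa)^D$. Comparing with \eqref{eq:Q}, we find a retained $\zeta$ with
$$|u(y)-\zeta(y)|\le C\delta^{N_0}\kappa^{-1}.$$
The sets $A$ have $\delta^{N_0}$-dense union and $u$ is $\theta$-H\"older. So at \emph{every} point of $B(x_*,\kappa^2)$, some retained $\zeta$ is within $C\delta^{\theta N_0}+C\delta^{N_0}\kappa^{-1}\le C\delta^{N_1+1}$ of $u$. Taking real parts of Taylor polynomials, we obtain real polynomials $p_1,\dots,p_J$ of degree at most $N_1$, with $J\le D\delta^{-n_0}$, such that
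$$\min_i|u-p_i|\le\delta^{N_1}\qquad\text{on }B(x_*,\kappa^2).$$

It remains to select a single polynomial. Rescale $B(x_*,\kappa^2)$ to unit size, and apply Lemma \ref{lem:poly} at scale $\delta^{2n_0+1}$ to the nonzero differences $p_i-p_{i'}$. There are at most $C\delta^{-2n_0}$ of them. We obtain a ball $B'\subset B(x_*,\kappa^2)$, of radius at least $C^{-1}\delta^{4n_0+3}$, on which each $|p_i-p_{i'}|$ is constant up to a factor $C$.

The relatively closed sets $Z_i=\{y\in B':|u(y)-p_i(y)|\le\delta^{N_1}\}$ cover $B'$. If $Z_i$ meets $Z_{i'}$, then $|p_i-p_{i'}|\le C\delta^{N_1}$ on all of $B'$. Since $B'$ is connected, any two nonempty $Z_i$ are linked by a chain of at most $J$ such intersections. Hence, for any $i$ with $Z_i\ne\emptyset$,
$$|u-p_i|\le CJ\delta^{N_1}\le\delta^{N_1-n_0-1}=r^N\qquad\text{on }B'.$$
The polynomial $p_i$ has bounded degree and is bounded on $B'$, so $\|D^jp_i\|\le C_jr^{-j}$ there. Finally, $B'$ contains a ball of radius $r$.
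\end{proof}

\section{Cohomological equations for accessible systems}\label{sec:acc}
An approximation that holds on a whole ball can be moved along a leg. The proof uses only the domination between $E^s$ and $E^c\oplus E^u$, or its unstable counterpart.

\begin{proposition}\label{prop:move}
There is $a\ge1$ such that for every integer $N'\ge1$ there is an integer $N$ with the following property. Given $\mathbf C$, there are $\mathbf C'$ and $r_0>0$ such that, if $r<r_0$ and $u$ is $(N,\mathbf C)$-regular on $B(y,r)$, then $u$ is $(N',\mathbf C')$-regular on $B(y',r^a)$ for all $y'\in\cF^s_1(y)\cup\cF^u_1(y)$.
\end{proposition}
\begin{proof}
By symmetry let $y'\in\cF_1^s(y)$. Let $v$ be the approximation on $B(y,r)$. Put $E^{cu}=E^c\oplus E^u$, and use a continuous adapted metric in which $E^c\perp E^u$. With $\nu=\|Df|_{E^s}\|$, there is $\eta>0$ such that
$$\nu\le e^{-3\eta},\qquad\nu\,\|(Df|_{E^{cu}})^{-1}\|\le e^{-2\eta}.$$

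\medskip\noindent\emph{Step 1: rescaled charts.}
Write points of $\R^d$ as $(t,z)\in\R^{\dim E^s}\times\R^{\dim E^{cu}}$, with the maximum of the two Euclidean norms. Let $I_i$ map the two factors isometrically onto $E^s(f^iy)$ and $E^{cu}(f^iy)$. Using the exponential map of the smooth metric, define
$$\Psi_i=\exp_{f^iy}\circ\,(w_iI_i),\qquad w_{i+1}=e^\eta\nu(f^iy)\,w_i.$$
Here $w_0$ is a small constant multiple of $r$, chosen so that $\Psi_0(B(0,10))\subset B(y,r)$. Note that $w_i\le e^{-2\eta i}w_0$.

The map $g_i=\Psi_{i+1}^{-1}\circ f\circ\Psi_i$ has the form
$$g_i(t,z)=\big(A_it+R_i(t,z),\ B_iz+R_i'(t,z)\big),\qquad\|A_i\|,\ \|B_i^{-1}\|\le e^{-\eta}.$$
The linear parts of $g_i^{\pm1}$ are uniformly bounded. Their nonlinear parts vanish at $0$ and are $O(r)$ in each $C^j$ norm on $B(0,10)$.

Put $n=\lceil8\eta^{-1}\log(1/r)\rceil$. By uniform continuity of $\nu$, the distance from $f^ny$ to $f^ny'$ is at most $Ce^{\eta n/2}\prod_{i<n}\nu(f^iy)$. Hence
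\begin{equation}\label{eq:target}
|\Psi_n^{-1}(f^ny')|\le Ce^{-\eta n/2}r^{-1}\le Cr^3.
\end{equation}

For $|z|\le1$, consider the equations
$$t_{i+1}=A_it_i+R_i(t_i,z_i),\quad z_i=B_i^{-1}\big(z_{i+1}-R_i'(t_i,z_i)\big),\quad t_0=0,\quad z_n=z.$$
They define a uniform contraction on sequences $(t_i,z_i)_{0\le i\le n}$ of norm at most $2$, and its derivatives are bounded independently of $n$. The fixed point is an orbit $Y_i(z)=(t_i,z_i)$ of the maps $g_i$. Each derivative of $Y_i$ in $z$ is bounded independently of $i$, $n$ and $r$. Write $Y_n(z)=(\psi(z),z)$. Then $\psi(0)=0$, and the first equation gives $\|D\psi\|=O(r)$.

Near $f^ny$ we use the coordinates
$$\Theta(t,z)=\Psi_n(\psi(z)+t,z),\qquad|t|,|z|\le1,$$
and we put $U=u\circ\Theta$.

\medskip\noindent\emph{Step 2: an approximation on a thin slab.}
Fix a constant $\Lambda_1\ge\max\{e^\eta,\,2\sup\|Dg_i^{-1}\|\}$ depending only on $f$, and put $\rho=\Lambda_1^{-n}$. Then $r^{a_0}\le\rho\le r^8$, where $a_0$ depends only on $f$. For $|t|\le\rho$ and $|z|\le1$, write the backward orbit of $(\psi(z)+t,z)$ as $Y_i(z)+\Lambda_1^{-i}e_i$. Then $e_n=(t/\rho,0)$ and
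$$e_i=\Lambda_1^{-1}\left(\int_0^1D(g_i^{-1})\big(Y_{i+1}(z)+s\Lambda_1^{-i-1}e_{i+1}\big)\,ds\right)e_{i+1}.$$
The right side is a $\frac12$-contraction in $e_{i+1}$ that fixes $0$, and its derivatives in $(e_{i+1},z)$ are uniformly bounded. So $|e_i|\le1$. By induction on the order, each derivative of $e_i$ with respect to $(t/\rho,z)$ is bounded uniformly in $i$ and $n$.

On the slab $|t|\le\rho$, $|z|\le1$, define
$$V=(v+S_n\varphi)\circ f^{-n}\circ\Theta.$$
The derivatives of $v\circ\Psi_0$ are bounded. Those of $\varphi\circ\Psi_i$ are $O(w_i)$, which is summable. Since $u\circ f^n=u+S_n\varphi$, we obtain
\begin{equation}\label{eq:slab}
|U-V|\le r^N,\qquad|\partial_t^\alpha\partial_z^\beta V|\le C_{\alpha\beta}\,\rho^{-|\alpha|}.
\end{equation}

\medskip\noindent\emph{Step 3: improving the derivatives in $t$.}
In the coordinates $\Theta$, local stable leaves are graphs over $t$, with slope at most $\frac12$ and uniformly bounded derivatives. For $|z|\le\frac12$, write the leaf through $(0,z)$ as $\{(t,z+\gamma_z(t)):|t|\le\frac12\}$. For a function $H(t,z)$, put $H^z(t)=H(t,z+\gamma_z(t))$. By Lemma \ref{lem:leaf}, the functions $U^z$ have uniformly bounded derivatives.

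Let $k$ be an integer to be chosen, and take $N\ge3a_0k$. On $|t|\le\rho$, the function $U^z-V^z$ is at most $\rho^{3k}$, and its derivatives of order $3k$ are $O(\rho^{-3k})$. So its Taylor polynomial of degree $3k-1$ at $0$ is $O(\rho^{3k})$ on $|t|\le\rho^2$. It follows that
\begin{equation}\label{eq:jets}
|\partial_t^\alpha(U^z-V^z)(0)|\le C\rho^{3k-2|\alpha|}\le C\rho^k\qquad\text{for }|\alpha|\le k.
\end{equation}
In particular the Taylor coefficients of $V^z$ of order at most $k$ are bounded. Put $V_\alpha(z)=\partial_t^\alpha V(0,z)/\alpha!$.

\begin{claim}
For $|\alpha|\le k$, every $\beta$ and $|z|\le r$, we have $|\partial^\beta V_\alpha(z)|\le C_\beta\, r^{-|\alpha|-|\beta|}$.
\end{claim}

We use induction on $|\alpha|$. Since $\gamma_z(0)=0$, the coefficient of $t^\alpha$ in $V^z$ equals $V_\alpha(z)$ plus a combination, with bounded coefficients, of terms
$$\partial^\beta V_{\alpha'}(z),\qquad|\alpha'|<|\alpha|,\quad|\alpha'|+|\beta|\le|\alpha|.$$
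Hence $|V_\alpha|\le Cr^{-|\alpha|}$ on $|z|\le r$. For $j>|\beta|$, the interpolation inequality on this ball reads
$$r^{|\beta|}\sup|\partial^\beta V_\alpha|\le C\big(\sup|V_\alpha|+r^j\sup\|D^jV_\alpha\|\big).$$
By \eqref{eq:slab}, the last term is at most $Cr^j\rho^{-k}$. This is bounded if $j\ge a_0k$, and the claim follows.

\medskip\noindent\emph{Step 4: extension along the leaves.}
Put $W(t,z)=\sum_{|\alpha|\le k}V_\alpha(z)t^\alpha$. By the claim, $\|D^jW\|\le C_jr^{-j}$ on $|t|,|z|\le r$. For $|z|\le r/2$, the functions $W^z$ and $V^z$ have the same Taylor polynomial of degree $k$ at $0$. Thus \eqref{eq:jets} and Taylor's formula give
$$|U^z(t)-W^z(t)|\le C\big(\rho^k+r^{-(k+1)}|t|^{k+1}\big)\le Cr^k\qquad\text{for }|t|\le r^2.$$
These pieces of leaves cover the box $\{|t|\le r^2,\ |z|\le r/4\}$. So $|U-W|\le Cr^k$ on the box.

Both $w_n^{-1}$ and $\Lambda^n$ are at most a fixed power of $1/r$. So there is $a_1$, independent of $k$ and $N$, such that the $j$-th derivatives of $\Theta^{-1}\circ f^n$ and of $S_n\varphi$ are at most $C_jr^{-a_1j}$. Put $a=a_1+3$. By \eqref{eq:target}, $\Theta^{-1}\circ f^n$ maps $B(y',r^a)$ into the box. On this ball, the function
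$$v'=W\circ\Theta^{-1}\circ f^n-S_n\varphi$$
satisfies $|u-v'|\le Cr^k$ and $\|D^jv'\|\le C_j'r^{-aj}$. It remains to choose $k\ge aN'+1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Fix $N$. Start from the ball given by Proposition \ref{prop:ball}, with a sufficiently large order. By Lemma \ref{lem:K}, its center is joined to any point by $K$ legs. Apply Proposition \ref{prop:move} along each leg. We obtain $\mathbf C$ such that $u$ is $(N,\mathbf C)$-regular on $B(y,r)$ for every $y\in M$ and all small $r$, uniformly in $y$.

In a chart, let $\Delta_h^N$ be the $N$-th finite difference with step $h$. Taking $r=|h|^{1/2}$, we get
$$|\Delta_h^Nu|\le C\big(r^N+|h|^Nr^{-N}\big)\le C|h|^{N/2}.$$
By the characterization of H\"older--Zygmund spaces by differences \cite{Tr}, $u$ is $C^j$ for every integer $j<N/2$. Since $N$ is arbitrary, $u$ is $C^\infty$.
\end{proof}

\section{Cohomological equations for non-uniformly hyperbolic systems}\label{sec:nuh}
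We now find a point where $u$ is approximately smooth. The following lemma is a variant of the results of Journ\'e \cite{J} and de la Llave \cite{dlL}. We include a proof of the form that we need.

\begin{lemma}\label{lem:journe}
Let $G$ be a Borel set of positive volume. Suppose that through each $y\in G$ pass two $C^\infty$ discs $\mathcal D_y^-$ and $\mathcal D_y^+$, of fixed complementary dimensions and transverse at $y$. Assume that:
\begin{enumerate}
\item the discs have uniform size around $y$, and for each $j$ the discs and the restrictions of $u$ to them have uniformly bounded $C^j$ norms;
\item the spaces $T_y\mathcal D_y^\pm$ are H\"older continuous in $y\in G$.
\end{enumerate}
Then $u$ is approximately smooth at each density point $x_0\in G$.
\end{lemma}
\begin{proof}
Choose coordinates $(s,t)$ centered at $x_0$ in which $\mathcal D^-_{x_0}$ is tangent to the $s$-plane and $\mathcal D^+_{x_0}$ to the $t$-plane. Let $\vartheta\le\frac12$ be a H\"older exponent in (2). Rescale the coordinates by a small $r$, and put $\eta=r^\vartheta$.

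For $y\in G\cap[-1,1]^d$, the two discs cross $[-2,2]^d$ as a \emph{horizontal} graph $t=h_y(s)$ and a \emph{vertical} graph over $t$. The derivatives of order $l\ge1$ of these graphs are $O(\eta^l)$. The derivatives of order $l\ge0$ of $u$ along them are also $O(\eta^l)$.

Fix $D$. Choose finite sets $\{s_i\}$ and $\{t_j\}$ in the open unit cubes, on which interpolation by polynomials of degree at most $D$ is uniquely solvable. By Taylor's formula, for any small perturbation $\{s_i'\}$ of $\{s_i\}$ and any smooth $H(s)$,
\begin{equation}\label{eq:nodes}
\|H\|_{C^D}\le C\big(\max_i|H(s_i')|+\sup\|D^{D+1}H\|\big).
\end{equation}
The same holds in the variable $t$.

Since $x_0$ is a density point, we can choose vertical graphs through points of $G$ at distance $o(1)$ from $(s_i,0)$. Likewise we choose horizontal graphs $h_j$ through points of $G$ at distance $o(1)$ from $(0,t_j)$. Their intersections form an $o(1)$-perturbation of the grid $\{(s_i,t_j)\}$. So there is a polynomial
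$$P(s,t)=\sum_{|\alpha|\le D}P_\alpha(t)s^\alpha,\qquad\deg P_\alpha\le D,$$
equal to $u$ at all the intersections. Put $\omega=\max_\alpha\eta^{-|\alpha|/2}\|P_\alpha\|$.

Let $h$ be any of the horizontal graphs $h_y$, and put $H(s)=P(s,h(s))$. The $l$-th derivative of $P_\alpha\circ h$ is $O(\eta^l\|P_\alpha\|)$. By Leibniz's rule, for $|\alpha|\le D$,
\begin{equation}\label{eq:leibniz}
\frac{\partial^\alpha H(0)}{\alpha!}=P_\alpha(h(0))+O\big(\omega\eta^{(|\alpha|+1)/2}\big),\qquad\|D^{D+1}H\|\le C\omega\eta^{(D+2)/2}.
\end{equation}
For $h=h_j$, the function $H(s)-u(s,h_j(s))$ vanishes on a perturbation of $\{s_i\}$. By \eqref{eq:nodes}, its $C^D$ norm is at most $C(1+\omega)\eta^{(D+2)/2}$. Hence
$$|P_\alpha(h_j(0))|\le C\big(\eta^{|\alpha|}+\omega\eta^{(|\alpha|+1)/2}\big).$$
The points $h_j(0)$ form a perturbation of $\{t_j\}$, so $\|P_\alpha\|$ satisfies the same bound. Thus $\omega\le C+C\omega\eta^{1/2}$, and $\omega\le C$ for small $r$.

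Therefore $|u-P|\le C\eta^{D/2}$ on the chosen horizontal graphs. By symmetry the same holds on the chosen vertical graphs. Any other horizontal graph $h_y$ meets the chosen vertical ones over a perturbation of $\{s_i\}$. By \eqref{eq:nodes} and \eqref{eq:leibniz}, the bound holds on $h_y$ too, and in particular at $y$.

Return to the original coordinates, and put $N=\vartheta D/2$. For every small $r$ we have found a polynomial $P^{(r)}$ of degree at most $2D$ with $|u-P^{(r)}|\le Cr^N$ on $G\cap[-r,r]^d$. The set $G$ fills more than half of each small cube centered at $x_0$. So the coefficients of degree $l$ of $P^{(r)}-P^{(r/2)}$ are $O(r^{N-l})$.

Sum these bounds over dyadic $r$. The coefficients of $P^{(r)}$ of degree $l<N$ converge, with error $O(r^{N-l})$. Those of degree $l\ge N$ are $O(r^{N-l}|\log r|)$. The limiting coefficients define a polynomial that differs from $u$ by $O(|y|^{N-1})$ on $G$. Since $D$ is arbitrary, the lemma follows.
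\end{proof}

We use Pesin theory in the following form. Its constants are measurable functions of the point. They are made uniform for all $j$ at once by discarding a set of measure at most $2^{-j-1}\varepsilon$ for the $j$-th estimate.

\begin{theorem}\label{thm:pesin}
{\rm(\cite{Ru,PS,BaPe,KS})} Let $\mu$ be an invariant probability of a $C^\infty$ diffeomorphism $f$, and let $\varepsilon>0$. There is a compact set $G_0$ with $\mu(G_0)>1-\varepsilon$, and a continuous family of $C^\infty$ local stable manifolds $W^-(y)$, $y\in G_0$, with the following properties.
\begin{enumerate}
\item The disc $W^-(y)$ is tangent at $y$ to the sum $E^-(y)$ of the Oseledets spaces with negative exponents. The map $y\mapsto E^-(y)$ is H\"older on $G_0$.
\item The discs have uniform size. For each $j$, their $C^j$ norms are bounded, and the derivatives of orders $1,\dots,j$ of $f^n|_{W^-(y)}$ decay exponentially, uniformly in $y$.
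\item The discs form an absolutely continuous lamination. In particular, the discs through a subset of positive volume of a smooth transversal fill a set of positive volume.
\end{enumerate}
The same holds for the local unstable manifolds $W^+(y)$, with $f^{-1}$ in place of $f$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:B}]
We first prove II. By Theorem \ref{thm:A}, it is enough to check the hypotheses of Lemma \ref{lem:journe}. For $y'\in W^-(y)$, continuity of $u$ gives
\begin{equation}\label{eq:series}
u(y')=u(y)-\sum_{n\ge0}\big(\varphi(f^ny')-\varphi(f^ny)\big).
\end{equation}
By Theorem \ref{thm:pesin}(2), $u$ is uniformly $C^\infty$ on the discs $W^-(y)$, $y\in G_0$. The same holds on the discs $W^+(y)$.

\medskip\noindent\emph{Case (a).}
Let $G\subset G_0$ be a compact set of positive $\mu$-measure on which $\dim W^\pm(y)$ are constant. Since $\mu\ll m$, it has positive volume. If there is no zero exponent, take $\mathcal D_y^\pm=W^\pm(y)$.

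In general, shrink $G$ so that fixed invariant vector fields $Z_1,\dots,Z_q$ form a basis of the space of exponent zero at each point of $G$. For $z\in\R^q$, let $\Phi_z$ be the composition of their flows for the times $z_1,\dots,z_q$. It commutes with $f$, so $u\circ\Phi_z$ solves the equation with data $\varphi\circ\Phi_z$. By Lemma \ref{lem:leaf},
$$u\circ\Phi_z=\mathcal S(\varphi\circ\Phi_z)+\int u\cdot|\det D\Phi_z^{-1}|\,dm.$$
Hence $z\mapsto u\circ\Phi_z$ is a $C^\infty$ map into $C^0(M)$.

Apply \eqref{eq:series} to $u\circ\Phi_z$ and $\varphi\circ\Phi_z$. It shows that $(z,y')\mapsto u(\Phi_zy')$ is uniformly $C^\infty$ for small $z$ and $y'\in W^-(y)$. Take $\mathcal D_y^+=W^+(y)$, and let $\mathcal D_y^-$ be a disc of small fixed size around $y$ in $\bigcup_z\Phi_z(W^-(y))$. Its tangent space at $y$ is $E^-(y)\oplus\operatorname{span}\{Z_i(y)\}$, which is H\"older on $G$. So Lemma \ref{lem:journe} applies.

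\medskip\noindent\emph{Case (b).}
Since $u$ also solves a cohomological equation over $f^{-1}$, we may assume that $\mu$ is a Gibbs $u$-state of $f$. The discs $W^-(y)$ are then everywhere tangent to $E^s\oplus E^c$. The set $G_0$ meets some local leaf of $\cF^u$ in a compact set of positive leaf volume. By Theorem \ref{thm:pesin}(3), the half-size discs through this set fill a set $G$ of positive volume.

For $y\in G$, let $\mathcal D_y^-$ be a full-size disc whose half-size disc contains $y$, and let $\mathcal D_y^+$ be the local leaf of $\cF^u$ through $y$. The bundles $E^s\oplus E^c$ and $E^u$ are H\"older \cite{BrP}. So Lemma \ref{lem:journe} applies again, and II is proved.

\medskip
Part I follows from II and Theorem \ref{thm:W}. By I, the space in III equals $\mathcal B\cap C^\infty(M)$, which is closed. The operator $\mathcal S$ maps it into $C^\infty(M)$ and is continuous into $C^0(M)$. By the closed graph theorem it is continuous into $C^\infty(M)$. This is the estimate in III.
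\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:generic}]
Among $C^2$ volume-preserving partially hyperbolic diffeomorphisms, accessibility holds on a $C^1$-open and dense set \cite{DW}. So does the property that all Lyapunov exponents are nonzero almost everywhere \cite[Theorem A$'$]{ACW}. The $C^\infty$ volume-preserving diffeomorphisms are $C^1$-dense \cite{Av}. Hence the intersection of these two sets is $C^1$-open and dense among the $C^\infty$ ones, and its elements satisfy (a).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:periodic}]
Necessity is clear. Conversely, subtract the common periodic average from $\varphi$. The volume is ergodic by \cite{BW}, and it is hyperbolic by assumption. For an ergodic hyperbolic measure of a $C^2$ diffeomorphism, a H\"older function with zero sum on every periodic orbit is a measurable coboundary \cite{KM,BaPe}; see also \cite{BaPo}. Part III of Theorem \ref{thm:W} gives a continuous solution, and Theorem \ref{thm:B} shows that it is $C^\infty$.
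\end{proof}

\end{document}
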